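# Sharp stability for spaces with almost Euclidean Dehn function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the Dehn function of a complete length space is asymptotically at most $1+\varepsilon$ times the Euclidean one. We prove that geodesic triangles in its asymptotic cones are ${\rm CAT}(0)$ up to an error of $C\varepsilon^{1/4}$ times their perimeter. For Riemannian manifolds the error is $C\varepsilon^{1/3}$ times the perimeter. Both exponents are optimal. The estimates come from an approximate form of Reshetnyak's majorization theorem. We also prove that a quadratic isoperimetric inequality with an arbitrary constant implies Lipschitz $1$-connectedness.

## 1. Introduction and statement of main results

The Dehn function of a metric space records the area that suffices to span all loops of a given length by discs. Its order of growth is a coarse invariant. When the growth is quadratic, the leading coefficient carries information about curvature. The purpose of this article is to determine how much.

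Let $X$ be a complete metric space. The filling area of a Lipschitz curve $c\colon S^1\to X$ is the infimum of the parametrized Hausdorff areas of maps $u\in W^{1,2}(D,X)$ with trace $c$. The Dehn function $\delta_X(r)$ is the supremum of the filling areas of curves of length at most $r$. Allowing only Lipschitz discs gives $\delta^{\rm Lip}_X\ge\delta_X$. As in [DG08], a geodesic triangle is called ${\rm CAT}(0,\nu)$ if distances between its points exceed those between their Euclidean comparison points by at most $\nu$.

Lytchak and Wenger [LW18] proved that a proper geodesic space with $\delta_X(r)\le r^2/4\pi$ is ${\rm CAT}(0)$. Wenger [Wen19] showed that if this bound holds asymptotically, then all asymptotic cones are ${\rm CAT}(0)$. Stadler and Wenger [SW25] removed properness and treated all curvature bounds. Ikonen and Wenger [IW26] found a simpler proof by showing that Dehn functions are stable under ultralimits. These stability results rest on limiting arguments, which give no rate when the constant exceeds $1/4\pi$. We obtain the optimal rate.

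**Theorem 1.1.** *There is a universal constant $C$ with the following property. Let $\varepsilon\ge0$ and let $X$ be a complete length space with*
$$\limsup_{r\to\infty}\frac{\delta_X(r)}{r^2}\le\frac{1+\varepsilon}{4\pi}.$$
*Then every geodesic triangle of perimeter $s$ in an asymptotic cone of $X$ is ${\rm CAT}(0,C\varepsilon^{1/4}s)$. If $X$ has property (ET), then every such triangle is ${\rm CAT}(0,C\varepsilon^{1/3}s)$.*

Property (ET) is recalled in Section 2. All Riemannian manifolds have it. The case $\varepsilon=0$ contains [Wen19, Theorem 1.1]. Our next result is the quantitative form of [Wen19, Theorem 1.3].

**Theorem 1.2.** *Let $X$ be a complete length space with $\delta_X(r)\le\frac{1+\varepsilon}{4\pi}r^2$ for all $r\in(0,r_0)$. Then every geodesic triangle in $X$ of perimeter $s<r_0$ is ${\rm CAT}(0,C\varepsilon^{1/4}s)$, and it is ${\rm CAT}(0,C\varepsilon^{1/3}s)$ if $X$ has property (ET).*

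Neither exponent can be increased.

**Theorem 1.3.** *There is $c_0>0$ such that for every sufficiently small $\varepsilon>0$ the following spaces exist, both satisfying $\delta^{\rm Lip}(r)\le\frac{1+\varepsilon}{4\pi}r^2$ for all $r$:*

1. *a complete Finsler strip containing a geodesic triangle of some perimeter $s$ which is not ${\rm CAT}(0,c_0\varepsilon^{1/4}s)$;*
2. *a complete Riemannian plane containing a geodesic triangle of some perimeter $s$ which is not ${\rm CAT}(0,c_0\varepsilon^{1/3}s)$.*

*The exponents in Theorem 1.1 are optimal as well, even among proper spaces.*

Theorems 1.1 and 1.2 follow from Theorem 6.1. It says that every closed curve of length $L$ is majorized by a convex planar curve, up to an additive error $C\varepsilon^{1/2}L$, or $C\varepsilon^{2/3}L$ under property (ET). We do not know whether this error can be made multiplicative.

For large $\varepsilon$ these estimates are empty, but a part of Reshetnyak's theorem survives.

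**Theorem 1.4.** *Let $X$ be a complete length space with $\delta_X(r)\le Kr^2$ for all $r>0$. Then every $L$-Lipschitz map $S^1\to X$ has an $ML$-Lipschitz extension to $\overline D$, where $M$ depends only on $K$.*

This answers a question recorded in the introduction of [Wen19]. Lytchak, Wenger and Young [LWY20] had obtained $\alpha$-Hölder extensions in proper spaces for every $\alpha<1$. By [IW26], Theorem 1.4 applies to every asymptotic cone of a complete length space with $\limsup_{r\to\infty}\delta_X(r)/r^2<\infty$.

We now outline the proof of Theorem 6.1. It does not use solutions of Plateau's problem. We take an almost minimal filling and parametrize it almost conformally. For a minimal disc and $\varepsilon=0$, the conformal factor is log-subharmonic [BR33], [LW18], and so it lies below that of a flat disc with the same boundary lengths. For $\varepsilon>0$ an error is made at every scale, and there are infinitely many scales near the boundary. We average along the boundary, which reduces the problem there to one dimension, and test the isoperimetric inequality on discs with a small cap removed. This step produces the exponents. It lets us move slightly inside the disc and smooth the metric. A maximum principle then compares the smoothed metric with a flat one.

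The paper is organized as follows. Section 2 collects background. In Section 3 we associate a field of norms with a filling. Section 4 contains the interior and boundary estimates, and Section 5 the construction of the flat disc. Theorems 1.1–1.3 are proved in Section 6 and Theorem 1.4 in Section 7.

## 2. Preliminaries

### 2.1. Basic notation and conventions

We identify $\mathbb R^2$ with $\mathbb C$ and write $D$ for the open unit disc. The mean of $f$ over $A$ is $\operatorname{av}_Af$. For a kernel $k$ on the plane we put $k_R(z)=R^{-2}k(z/R)$. The letter $C$ denotes universal constants which may change from line to line.

In Sections 3–6, $\theta>0$ is smaller than a universal constant and $P$ denotes quantities of the form $\theta^{-C}$. We treat the general case (G) and the case (E) of property (ET) together:
$$\text{(G)}\quad \varepsilon=\theta^4,\ \ \sigma=C_0\theta^2;\qquad\qquad\text{(E)}\quad\varepsilon=\theta^3,\ \ \sigma=0.$$
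Here $C_0$ is a large universal constant. The number $b>0$ is an additive error, chosen sufficiently small in terms of $\theta$ alone. It will be multiplied by $P$ a bounded number of times, and we keep calling it $b$.

### 2.2. Sobolev maps

We refer to [KS93], [HKST15] and [LW17]. A map $u\in W^{1,2}(D,X)$ has an approximate metric derivative $\operatorname{md}u_z$, which is a seminorm, at almost every $z$. Its area is $\int_D\mathbf J(\operatorname{md}u_z)\,dz$, where $\mathbf J(s)=\pi/|\{s\le1\}|$. Its energy is $\int_D\|\operatorname{md}u_z\|^2dz$, where $\|s\|=\max_{S^1}s$.

A seminorm is *Euclidean* if its square is a quadratic form. The space $X$ has *property (ET)* if $\operatorname{md}u_z$ is Euclidean almost everywhere, for every $u$.

For a suitable representative of $u$ there is a Borel function $N\in L^2(D)$ with the following property. If $\gamma$ is a Lipschitz curve with $\int_\gamma N\,ds<\infty$, then $u\circ\gamma$ is absolutely continuous with speed $\operatorname{md}u(\gamma')$. Sobolev maps with matching traces can be glued. They can also be precomposed with quasiconformal homeomorphisms; the chain rule then holds and area is preserved.

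### 2.3. Three known results

* **Majorization** [Res68]. For a closed unit speed curve $c$ in a ${\rm CAT}(0)$-space there is a closed convex unit speed curve $\bar c$ of the same length in $\mathbb R^2$, possibly a doubled segment, with $d(c(s),c(t))\le|\bar c(s)-\bar c(t)|$ for all $s,t$.
* **Ultralimits** [IW26, Theorem 1.3]. If complete length spaces $X_m$ satisfy $\delta_{X_m}\le\delta$ on $(0,r_0)$, with $\delta$ continuous, then so does every ultralimit of them. Such an ultralimit is complete and geodesic.
* **Blaschke–Santaló stability** [Iva15]. If $\varepsilon$ is small and an origin-symmetric planar convex body $B$ and its polar satisfy $|B||B^\circ|\ge\pi^2/(1+\varepsilon)$, then $B$ has Banach–Mazur distance at most $1+C\sqrt\varepsilon$ from the disc.

**Lemma 2.1.** *Let $X$ be complete and geodesic, with $\delta_X(r)\le\frac{1+\varepsilon}{4\pi}r^2$ for small $r$, and let $u\in W^{1,2}(D,X)$. Then almost every $\operatorname{md}u_z$ is within a factor $1+C\sqrt\varepsilon$ of a Euclidean seminorm.*

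*Proof.* Degenerate seminorms on $\mathbb R^2$ are Euclidean. For almost every other $z$, finite subsets of $V=(\mathbb R^2,\operatorname{md}u_z)$ embed in $X$ at arbitrarily small scales, with distortion arbitrarily close to $1$. Given a convex body $K\subset V$, embed a fine net of $\partial K$, join consecutive points by geodesics, and fill the resulting curve. Map the filling to $\ell^\infty\supset V$ by a Lipschitz extension of the inverse embedding. Since planar discs minimize area [BI12], we obtain
$$\mathcal H^2_V(K)\le\tfrac{1+\varepsilon}{4\pi}\,\ell_V(\partial K)^2.$$
The details are in the proof of [Wen19, Theorem 3.1], which up to this point does not use the value of the constant.

Let $B$ be the unit ball of $V$ and take $K=iB^\circ$. Then $\ell_V(\partial K)=2|K|$ and $\mathcal H^2_V(K)=\pi|K|/|B|$. Hence $|B||B^\circ|\ge\pi^2/(1+\varepsilon)$, and [Iva15] applies. ∎

## 3. Fields of norms associated with fillings

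A *field* on a planar open set $U$ is a Borel family of seminorms $F_z$ whose *mean* $f(z)=\operatorname{av}_{S^1}F_z$ is locally square integrable and satisfies
$$|F_z(e^{i\varphi})-f(z)|\le\sigma f(z),\qquad\Big|\int_0^{2\pi}F_z(e^{i\varphi})e^{2i\varphi}d\varphi\Big|\le\sigma^2f(z).\tag{3.1}$$
We write $\ell_F$ for the associated length. By a *domain* we mean a biLipschitz image of $D$.

Let $\mu$ be a measure on $\partial U$. The pair $(F,\mu)$ is *admissible* for a class of domains $\Omega\subset U$ if there is a Borel function $N$, square integrable on bounded sets, such that
$$\sqrt{4\pi}\,\|f\|_{L^2(\Omega)}\le(1+C\varepsilon)\big(\ell_F(\partial\Omega\cap U)+\mu(\partial\Omega\cap\partial U)\big)+b\tag{3.2}$$
for all $\Omega$ in the class with $\int_{\partial\Omega\cap U}N^2ds<\infty$. We omit $\mu$ when the domains stay away from $\partial U$.

Two operations preserve (3.1) and admissibility, up to changing $C$ and $b$.

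* *Averaging.* Pairs may be integrated against a finite measure, by Minkowski's inequality. The functions $N^2$ are integrated too, and $b$ is multiplied by the total mass.
* *Pulling back.* Suppose $\Psi$ is biLipschitz on the domains considered and $\|D\Psi-A\|\le C\varepsilon|A|$ for a continuous, nowhere vanishing complex function $A$. The pull-back is $F_{\Psi(z)}(A(z)\,\cdot)$. It is admissible because lengths and areas change by factors $1+O(\varepsilon)$.

We say that a complete length space $X$ satisfies **(H)** if
$$\delta_X(r)\le\tfrac{1+\varepsilon}{4\pi}r^2+b^2\qquad(0<r\le1),$$
and if it satisfies the conclusion of Lemma 2.1 in case (G), or has property (ET) in case (E).

**Proposition 3.1.** *Let $X$ satisfy (H) and let $c\colon S^1\to X$ have constant speed and length $0<L\le1$. Then there are $u\in W^{1,2}(D,X)$ and a field $F\ge\operatorname{md}u$ on $D$ such that:*

1. *$u$ is Lipschitz near $S^1$, and $u|_{S^1}$ is a reparametrization of $c$ by a diffeomorphism;*
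2. *the length measure $\mu$ of $u|_{S^1}$ gives mass $L/3$ to each arc between consecutive cube roots of unity;*
3. *$\|f\|_{L^2(D)}\le1$, and $(F,\mu)$ is admissible for all domains in $D$.*

*Proof.* Choose a filling $u_0$ whose area is within $b^2$ of the infimum. We may assume $u_0(z)=c(z/|z|)$ for $|z|\ge1/2$. Put
$$s_z^2=(\operatorname{md}u_{0,z})^2+t^2\big(1+\|\operatorname{md}u_{0,z}\|^2\big)|\cdot|^2 .$$
By dominated convergence we can fix $t>0$ with $\int\mathbf J(s_z)\,dz\le\operatorname{Area}(u_0)+b^2$.

The unit balls of the $s_z$ have uniformly bounded eccentricity. Apply the measurable Riemann mapping theorem to their ellipses of inertia. This gives a quasiconformal homeomorphism $\psi$ of $\overline D$ such that the unit ball $B_z$ of $F_z=s_{\psi(z)}\circ D\psi(z)$ satisfies $\int_{B_z}\xi^2\,d\xi=0$ for almost every $z$. Near $S^1$ the ellipse field is smooth, so $\psi$ is a diffeomorphism there, up to the boundary. Set $u=u_0\circ\psi$. Precomposing with a Möbius map, we arrange (2).

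In case (E) the balls $B_z$ are round. In case (G) each $B_z$ is within a factor $1+C\theta^2$ of an ellipse. Since $B_z$ has isotropic inertia, this ellipse is within a factor $1+C\theta^2$ of a disc. Hence $F_z(e^{i\varphi})=f(z)(1+e(\varphi))$, where $e$ has mean zero and $|e|\le C\theta^2$. Isotropy reads $\int(1+e)^{-4}e^{2i\varphi}d\varphi=0$, and expanding this gives (3.1). In both cases
$$\mathbf J(F_z)=f(z)^2\big/\operatorname{av}(1+e)^{-2}\ge(1-C\varepsilon)f(z)^2.\tag{3.3}$$
In particular $\|f\|_2\le1$.

Take $N\ge f$ as in Section 2.2, infinite on the null sets discarded above. Let $\Omega$ satisfy $\int_{\partial\Omega\cap D}N^2<\infty$. Then $u|_{\partial\Omega}$ is a $W^{1,2}$-curve of length at most $l=\ell_F(\partial\Omega\cap D)+\mu(\partial\Omega\cap S^1)$. Linear interpolation of parameters joins it to its constant speed parametrization by a Sobolev annulus of area zero. If $l\le1$, we may therefore replace $u|_\Omega$ by fillings of that parametrization, and almost minimality gives
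$$\operatorname{Area}(u|_\Omega)\le\tfrac{1+\varepsilon}{4\pi}l^2+2b^2.$$
If $l>1$, this follows from the bound on $\operatorname{Area}(u)$. Now (3.3) and the choice of $t$ imply (3.2). ∎

## 4. Estimates in the interior and at the boundary

Put $\tau=\theta^{1/2}$ in case (G) and $\tau=1$ in case (E). In both cases
$$\varepsilon+\sigma^2\tau^2+\sigma\tau^4\le C\theta^3\tau^2.\tag{4.1}$$
Fix a smooth, radial, radially nonincreasing probability density $k$ with compact support in $D$. Define
$$m(z)=\tfrac2\pi(1-|z|^2)_+,\qquad a=k*m_\tau,\qquad p(z)=-\frac{a'(|z|)}{2\pi a(0)|z|},$$
where $a'$ is the radial derivative. Both $a$ and $p$ are probability densities supported in $B(0,2)$. The derivatives of $a$ are bounded independently of $\theta$, and $C^{-1}\le a(0)\le C$. For locally integrable $\phi$, integration by parts gives
$$\partial_R(\phi*p_R)=\frac R{2\pi a(0)}\,\Delta(\phi*a_R).\tag{4.2}$$

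**Lemma 4.1.** *If $F$ is admissible for the round discs compactly contained in $B(z,2R)$, then*
$$R^2\Delta(f*a_R)(z)\ge-C\theta^3\operatorname{av}_{B(z,2R)}f-Pb/R.$$

*Proof.* Write $M=\operatorname{av}_{B(z,2R)}f$, $r=\tau R$, $F'=F*k_R$ and $f'=f*k_R$. Almost every disc of radius $r$ satisfies (3.2). Applying Cauchy–Schwarz and averaging over the centres gives
$$\operatorname{av}_{B(z,r)}f'\le\frac1{2\pi}\int_0^{2\pi}F'_{z+re^{i\varphi}}(ie^{i\varphi})\,d\varphi+C\varepsilon M+b/r.$$
Expand $F'_y(ie^{i\varphi})-f'(y)$ in $y$ around $z$ to third order, put $y=z+re^{i\varphi}$, and integrate in $\varphi$. The term of order zero integrates to zero. So do the terms of orders one and three, by the symmetry $\varphi\mapsto\varphi+\pi$. By (3.1), the second order term contributes $O(\sigma^2\tau^2M)$ and the remainder contributes $O(\sigma\tau^4M)$. Thus (4.1) yields
$$\operatorname{av}_{\partial B(z,r)}f'-\operatorname{av}_{B(z,r)}f'\ge-C\theta^3\tau^2M-b/r.$$
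By Green's formula the left side equals $\frac{r^2}8\Delta(f'*m_r)(z)=\frac{r^2}8\Delta(f*a_R)(z)$. ∎

Set $\lambda=\theta^{100}$. Let $\alpha$ be the probability density on $[\frac12,\frac32]$ proportional to $s^{-2}\int a_{1/4}(x+i(s-1))\,dx$.

**Lemma 4.2.** *Let $G$ be a field on the strip $\{0<y<1\}$, with mean $g$. Suppose that $(G,dx)$ is admissible for the domains of diameter at most $2$ with closure in $\{0\le y<1\}$. Suppose also that $G$ and $N$ depend only on $y$, and that $\int_0^1g\le\theta^{-45}$. Then*
$$\int\alpha(s)g(\lambda s)\,ds\le1+C\theta^2.$$

*Proof.* By Fubini's theorem, (3.2) applies to almost every dilate of the domains used below.

*Step 1: a rough bound.* Put $\bar g(y)=\operatorname{av}_{[0,y]}g$. Apply (3.2) to the square $(0,y)^2$. Since $\sqrt{4\pi}>7/2$, we obtain
$$\tfrac72\bar g\le1+g+2\bar g+b/y.$$
For almost every $y\ge b$ this gives $y\bar g'=g-\bar g\ge\frac12(\bar g-4)$. So $y^{-1/2}(\bar g-4)$ is nondecreasing on $[b,1]$, and
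$$\bar g(y)\le5\qquad(b\le y\le\theta^{90}).\tag{4.3}$$

*Step 2: finding scales on which $g$ is almost constant.* Define
$$U(t)=\int\alpha(s)g(e^ts)\,ds,\qquad U(t,\varphi)=\int\alpha(s)G_{e^ts}(e^{i\varphi})\,ds.$$
Put $t_-=\frac12\log b$, $t_0=\log\lambda$ and $t_1=\log\theta^{91}$. By (4.3), $|U|+|U'|\le C$ on $[t_-,t_1]$.

By the choice of $\alpha$, the quantity $U''-U'$ is a bounded positive multiple of $y^2\Delta(g*a_{y/4})(iy)$, where $y=e^t$. Lemma 4.1 therefore gives $U''-U'\ge-C\theta^3$ on $[t_-,t_1]$. Integrating $(e^{-t}U')'$ up to $t_1$, we get $U'\le C\theta^3$ on $[t_-,t_0]$.

Let $t_*$ maximize $U(t)+\theta^3t$ on $[t_-,t_0]$. Then $U(t_0)\le U(t_*)$ and $t_0-t_*\le C\theta^{-3}$. Maximality and the bound on $U'$ give
$$|U(t)-U(t_*)|\le C\theta^3(t_*-t)\qquad(t_-\le t\le t_*).\tag{4.4}$$
Let $J=[t_*-\theta^{-1},t_*]$. For small $b$, this interval lies to the right of $\frac14\log b$. For $0\le s\le\frac14|\log b|$ we have
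$$\Big|\int_JU(t-s,\varphi)\,dt-\int_JU(t,\varphi)\,dt\Big|\le C\theta^2s(1+s),\tag{4.5}$$
and the same holds for $U(t)$. Indeed, the left side is a difference of integrals over two intervals of length $s$. On both, the integrand is $U(t_*)+O(\theta^2(1+s))$, by (3.1) and (4.4).

*Step 3: truncated discs.* Let $r=(1+\cos\theta)^{-1}$ and let $\Omega$ be the part of $B(ir\cos\theta,r)$ above the real axis. It has height $1$ and area $\pi r^2(1+O(\theta^3))$, and its straight side has length at most $2r\theta$. Its circular side has tangent $e^{i\varphi}$ at height $y(\varphi)=r(\cos\theta-\cos\varphi)$, for $\theta<\varphi<2\pi-\theta$.

Apply (3.2) and Cauchy–Schwarz to $se^t\Omega$, and integrate against $\alpha(s)\,ds$. For $t\in J$ this gives
$$\operatorname{av}_\Omega U(t+\log y)\le(1+C\theta^3)\Big(\frac\theta\pi+\frac1{2\pi}\int_\theta^{2\pi-\theta}U(t+\log y(\varphi),\varphi)\,d\varphi\Big)+C\sqrt b.$$

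Integrate over $J$ and remove the shifts by $\log y$. Where $y\ge b^{1/4}$ we use (4.5). The total cost is $C\theta^2$, because $\log^2y$ has bounded mean on $\Omega$ and on its circular side. Below height $b^{1/4}$, the distribution of $y$ has density at most $C/\theta$ in both cases. By (4.3), this part contributes at most $Pb^{1/4}$.

By (3.1), the integral of $U(t,\varphi)$ over $|\varphi|\le\theta$ is at least $2\theta(1-\sigma)U(t)$. Hence $\bar U=\int_JU\,dt$ satisfies
$$\bar U\le(1+C\theta^3)\Big(\frac1\pi+\Big(1-\frac{(1-\sigma)\theta}\pi\Big)\bar U\Big)+C\theta^2.$$
Since $\bar U\le C/\theta$, it follows that $\theta\bar U\le1+C\theta^2$. Finally, (4.4) gives $U(t_0)\le U(t_*)\le\theta\bar U+C\theta^2$. ∎

## 5. Constructing a flat comparison disc

Put $\eta=\theta^6$. A *neck* of a closed curve is a pair of parameters which divide it into two arcs of length at least $\eta$ and whose images are at distance less than $\eta^2$.

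**Proposition 5.1.** *Let $X$ satisfy (H), and let $c\colon S^1\to X$ be a constant speed curve of length at most $1$ without necks. Then there is a closed curve $\bar c$ in a ${\rm CAT}(0)$-space such that*
$$\ell(\bar c|_I)\le(1+C\theta^2)\,\ell(c|_I)+C\eta,\qquad d(c(s),c(t))\le d(\bar c(s),\bar c(t))+C\eta$$
*for all arcs $I$ and all $s,t\in S^1$.*

The proof occupies this section. If $\ell(c)<3\eta$, a constant curve will do. Otherwise take $u$, $F$ and $\mu$ from Proposition 3.1, and define
$$\rho(z)=\min\{r:\mu(\bar B(z,r))\ge\eta\},\qquad z\in\overline D.$$
This function is positive and $1$-Lipschitz, and $1-|z|\le\rho(z)\le2$.

**Lemma 5.2.** *The number $S=\int_{S^1}\rho^{-1}ds$ is at most $C\eta^{-5}$.*

*Proof.* It suffices to integrate over those $\zeta\in S^1$ with $\rho(\zeta)\le1/3$. Let $A_\zeta=\{z\in D:2\rho(\zeta)<|z-\zeta|<3\rho(\zeta)\}$. By Proposition 3.1(2), each circle around $\zeta$ meeting $A_\zeta$ divides $S^1$ into arcs of mass at least $\eta$. As there are no necks, almost all of these circles have $F$-length at least $\eta^2$ in $D$. Cauchy–Schwarz gives $\int_{A_\zeta}f^2\ge\eta^4/C$.

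Fix $z$. If $z\in A_\zeta$ and $2^j\le|z-\zeta|<2^{j+1}$, then the annulus $\{2^{j-1}<|z-\cdot|<2^{j+2}\}$ has mass at least $\eta$. This happens for at most $3/\eta$ values of $j$. Hence $\int_{\{\zeta:z\in A_\zeta\}}\rho^{-1}ds\le C/\eta$. The claim follows from Fubini's theorem and $\|f\|_2\le1$. ∎

Parametrize $S^1$ by an $S$-periodic solution of $\zeta'(x)=i\rho(\zeta(x))\zeta(x)$. Since $\log\rho(\zeta(x))$ is $1$-Lipschitz, the image of $[x-\frac12,x+\frac12]$ lies in $B(\zeta(x),\rho(\zeta(x)))$. So the image of every unit interval has mass at most $\eta$.

For $0\le t\le\varepsilon$ and $|v|\le\varepsilon$ put
$$T_{t,v}(z)=z+t\rho(z)(v-z),\qquad\Psi_v(x+it)=T_{t,v}(\zeta(x)).$$
For $t>0$ the map $T_{t,v}$ sends $\overline D$ into $D$. Moreover
$$\|DT_{t,v}-1\|\le C\varepsilon,\qquad\|D\Psi_v-\zeta'(x)\|\le C\varepsilon|\zeta'(x)|.$$
As $|\zeta''|\le3|\zeta'|$, the map $\Psi_v$ is biLipschitz on sets of diameter at most $1/C$. Let $F^v$ be the pull-back of $F$ under $\Psi_v$, with $A=\zeta'$. Its mean $f^v$ has $L^2$-norm at most $C$ on each rectangle $[x,x+1]\times(0,\varepsilon)$.

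Let $\nu$ be the distribution of the map $T=T_{\varepsilon\lambda s,v}$, where $s$ and $v$ are independent with densities $\alpha$ and $k_\varepsilon$. Define the smoothed field
$$\hat F_z=\int F_{T(z)}\,d\nu(T).$$
It is admissible for the domains compactly contained in $D$. For fixed $t=\varepsilon\lambda s$, the average over $v$ of $f(T(z))$ is $(f*k_{\varepsilon t\rho(z)})(z-t\rho(z)z)$. Since $\|f\|_2\le1$, the mean $\hat f$ is Lipschitz on $\overline D$ and satisfies
$$\hat f\le P/\rho,\qquad|\nabla\hat f|\le P/\rho^2.\tag{5.1}$$

**Lemma 5.3.** *Every arc $I\subset S^1$ satisfies $\int_I\hat f\,ds\le(1+C\theta^2)\mu(I)+C\eta$.*

*Proof.* Write $I=\zeta(I')$ for an interval $I'$ of length at most $S$, and let $\chi(x)=e^{-\operatorname{dist}(x,I')}$. Then $\int\chi\le CS$ and $\int\chi\,d(\zeta^*\mu)\le M:=\mu(I)+C\eta$. Fix $v$ and put
$$G_t=\int_{\mathbb R}\chi(x)F^v_{x+it}\,dx.$$
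The averaged field $z\mapsto\int\chi(x)F^v_{x+z}\,dx$ is admissible for small domains. On $\{|\operatorname{Re}z|\le2\varepsilon\}$ it agrees with $G_{\operatorname{Im}z}$ up to a factor $e^{\pm2\varepsilon}$, and its boundary measure is at most $e^{2\varepsilon}M\,dx$. By translation invariance, $(G,M\,dx)$ is admissible for domains of diameter at most $2\varepsilon$, with $N$ depending only on the height.

The mean $g$ of $G$ satisfies $\int_0^\varepsilon g\le CS$, and $CS/(\varepsilon M)\le\theta^{-45}$ by Lemma 5.2. So Lemma 4.2 applies to the field $G_{\varepsilon y}/M$ and gives
$$\int\alpha(s)\int_If(T_{\varepsilon\lambda s,v}(\zeta))\,|d\zeta|\,ds\le\int\alpha(s)g(\varepsilon\lambda s)\,ds\le(1+C\theta^2)M.$$
Now average over $v$. ∎

Put $H=\hat f+\eta^6/\rho$, and let $h$ be the harmonic function on $D$ with boundary values $\log H$. By Lemmas 5.2 and 5.3,
$$\int_Ie^h\,ds\le(1+C\theta^2)\mu(I)+C\eta.\tag{5.2}$$

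**Lemma 5.4.** *We have $\hat f\le(1+C\theta^2)e^h$ on $\overline D$.*

*Proof.* We first estimate $h$. By (5.1), $P^{-1}\le\rho H\le P$ and $|\nabla\log H|\le P/\rho$. Fix $z\in D$ and put $y=1-|z|$. Let $\varpi$ be harmonic measure at $z$; its density is at most $Cy|\zeta-z|^{-2}$. The function $E(\zeta)=|\log H(\zeta)-\log H(z)|$ satisfies
$$e^{E(\zeta)}\le P\Big(1+\frac{|\zeta-z|}y+\frac{|\zeta-z|}{\rho(\zeta)}\Big).$$
Lemma 5.2 gives $\int e^{E/2}d\varpi\le P$. Hence $\int E\,d\varpi\le C\log(1/\theta)$ and $\int E^2d\varpi\le P$. By the Poisson formula,
$$P^{-1}\le\rho e^h\le P,\qquad y|\nabla h|\le B:=C\log(1/\theta).\tag{5.3}$$

Suppose $y\le\rho(z)/4$. Where $|\zeta-z|\le\sqrt{y\rho(z)}$ we have $E\le P\sqrt{y/\rho(z)}$, and the rest of $S^1$ has harmonic measure at most $C\sqrt{y/\rho(z)}$. By Cauchy–Schwarz,
$$|h(z)-\log H(z)|\le P\,(y/\rho(z))^{1/4}.\tag{5.4}$$
This also holds for $y>\rho(z)/4$, by (5.3).

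Set $w=\hat fe^{-h}$ and $q=(1-|z|^2)e^h$. By (5.3), $q$ equals $y/\rho$ up to a factor $P$, and in particular $q\le P$. By (5.4) there is $q_0=\theta^C$ such that $w\le1+\theta^2$ wherever $q\le2q_0$.

Let $\kappa=\theta^{5/2}$. Let $z_0$ maximize $wq^{-\kappa}$ on the compact set $\{q\ge q_0\}$, which we may assume nonempty. It suffices to show $w(z_0)\le1+\theta^2$, because $(P/q_0)^\kappa\le1+\theta^2$. Suppose this fails. Then $q(z_0)>2q_0$.

Let $\Phi$ be holomorphic with $|\Phi'|=e^h$ and $\Phi(z_0)=0$. On the disc of radius $(1-|z_0|)/(20B)$ around $z_0$, the function $\log\Phi'$ differs from $\log\Phi'(z_0)$ by at most $1/10$. So $\Phi$ is injective there, $\frac12\le q/q(z_0)\le2$, and the image contains $B(0,2R)$ with $R=q(z_0)/(200B)$.

We use $\Phi$ as a coordinate. In it, $\hat F$ is admissible with mean $w$, and
$$|\nabla w|\le P,\qquad|\nabla q|\le CB,\qquad\Delta\log q=-4q^{-2}.$$
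Since $\kappa B^2$ is small, $\Delta q^\kappa\le-\kappa q^{\kappa-2}$. Maximality and (4.2), applied to $q^\kappa$, give
$$(w*p_R)(0)\le w(0)\Big(1-\frac\kappa{CB^2}\Big).$$
Choose $R'=\theta^C<R$ with $(w*p_{R'})(0)\ge w(0)-\theta^3$. We have $w(0)\ge1$, and $w\le2w(0)$ on $B(0,2R)$. Integrating (4.2) from $R'$ to $R$ and using Lemma 4.1, we obtain
$$(w*p_R)(0)\ge w(0)\big(1-C\theta^3\log(1/\theta)\big).$$
Thus $\theta^{5/2}\le C\theta^3\log^3(1/\theta)$, which is false for small $\theta$. ∎

*Proof of Proposition 5.1.* Let $Y$ be $\overline D$ with the length metric $e^h|dz|$. It is the uniform limit, as $r\nearrow1$, of the smooth flat discs $(\overline D,e^{h(rz)}|dz|)$. These are ${\rm CAT}(0)$ by [ABB93], and hence so is $Y$.

For a rectifiable curve $\gamma$ in $\overline D$ we have $\int_{T\circ\gamma}N<\infty$ for $\nu$-almost every $T$, since $\int N\circ T\,d\nu$ is bounded. Averaging the lengths of $u\circ T\circ\gamma$ and using Lemma 5.4 gives
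$$\int d\big(u(Tz),u(Tz')\big)\,d\nu\le(1+C\theta^2)\,d_Y(z,z')\qquad(z,z'\in\overline D).\tag{5.5}$$
Put $e(x)=\int d\big(u(\zeta(x)),u(T\zeta(x))\big)\,d\nu$. For fixed $v$ and almost every $x$, the integrand is at most $C\int_0^{2\varepsilon\lambda}f^v(x+it)\,dt$. So the integral of $e$ over any unit interval is at most $C\sqrt\lambda<\eta$.

Every point of $S^1$ is therefore joined to a point where $e\le\eta$ by an arc of mass at most $\eta$. By (5.2), this arc has length at most $C\eta$ in $Y$. Now (5.5) yields
$$d(u(z),u(z'))\le(1+C\theta^2)\,d_Y(z,z')+C\eta\qquad(z,z'\in S^1).$$
Rescale $Y$ by $1+C\theta^2$ and let $\bar c$ be its boundary curve, parametrized to match $c$. ∎

## 6. The main result and its consequences

**Theorem 6.1.** *Let $\varepsilon>0$, $0<r_0\le\infty$ and $\varepsilon_m\to0$. Let $X_\omega$ be an ultralimit of complete length spaces $X_m$ with*
$$\delta_{X_m}(r)\le\frac{1+\varepsilon+\varepsilon_m}{4\pi}r^2+\varepsilon_m\qquad(0<r<r_0).$$
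*For every closed unit speed curve $c$ in $X_\omega$ of length $L<r_0$ there is a closed convex unit speed curve $\bar c$ in $\mathbb R^2$ of length $L$, possibly a doubled segment, such that*
$$d(c(s),c(t))\le|\bar c(s)-\bar c(t)|+C\varepsilon^{1/2}L\qquad\text{for all }s,t.$$
*If all $X_m$ have property (ET), then $\varepsilon^{1/2}$ may be replaced by $\varepsilon^{2/3}$.*

We first remove the hypothesis on necks. Let $\Lambda=1+C\theta^2\le2$ be the factor in Proposition 5.1, and let $A\eta$ be its additive error. Consider a closed curve with $n\ge2$ marked parameters. A *model with error $e$* assigns to each marked parameter $x$ a point $\bar x$ of one ${\rm CAT}(0)$-space, such that:

* $d(c(x),c(x'))\le d(\bar x,\bar x')+e$ for all marked $x,x'$;
* $d(\bar x,\bar x')\le\Lambda\,\ell(c|_{[x,x']})+e$ for consecutive marked $x,x'$.

**Lemma 6.2.** *If $X$ satisfies (H), every such marked curve of length $L\in[\eta,1]$ has a model with error $A\eta(n-2)+8\eta(L-\eta)$.*

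*Proof.* We use induction on $\lfloor2L/\eta\rfloor$. For $n=2$ a segment is a model with error $0$. If $n\ge3$ and there is no neck, Proposition 5.1 applies.

Otherwise cut the curve at a neck $\{x_0,x_1\}$, and close both arcs by a path of length $l<\eta^2$. The two new curves have lengths in $[\eta,L-\eta/2]$, with sum $L+2l$. If one of them carries all the marks, its model will do.

If not, mark $x_0$ on both curves, so that they have $n+2$ marks in total. Take models with errors $e_1,e_2$ as given by induction, and glue the two spaces at $\bar x_0$. The result is a ${\rm CAT}(0)$-space. By the triangle inequality it gives a model with error $e_1+e_2+2\Lambda l$. This is at most
$$A\eta(n-2)+8\eta(L+2\eta^2-2\eta)+4\eta^2\le A\eta(n-2)+8\eta(L-\eta).\qquad∎$$

*Proof of Theorem 6.1.* We may assume that $\varepsilon$ is small, and we define $\theta$ by (G) or (E). After rescaling, $1-\theta^2<L<1<r_0$. Let $n=\lceil\theta^{-2}\rceil$ and $x_j=c(jL/n)$.

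In case (G), the space $X_\omega$ satisfies (H), by [IW26] and Lemma 2.1. We join consecutive $x_j$ by geodesics.

In case (E), the space $X_m$ satisfies (H) for all large $m$. For a suitable such $m$ it contains $n$ points whose distances differ from those of the $x_j$ by at most $\theta^2$, with consecutive distances less than $1/n$. We join consecutive points by paths of length less than $1/n$.

In either case we obtain a marked curve of length at most $1$. It has a model with error $Cn\eta$, by Lemma 6.2, or trivially if it is shorter than $\eta$. Since $n^2\eta\le C\theta^2$, shrinking the model by a factor $1+C\theta^2$ gives
$$d(\bar x_j,\bar x_{j+1})\le L/n,\qquad d(x_i,x_j)\le d(\bar x_i,\bar x_j)+C\theta^2.$$
Attach segments to the model space at the points $\bar x_j$. We can then join consecutive $\bar x_j$ by paths of length exactly $L/n$. Reshetnyak's theorem, applied to the resulting curve, gives $\bar c$. Passing from the parameters $jL/n$ to arbitrary ones costs at most $2/n\le2\theta^2$. ∎

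*Proof of Theorems 1.1 and 1.2.* It suffices to treat small $\varepsilon>0$. Apply Theorem 6.1 to rescalings of $X$, or to the constant sequence. Consider a geodesic triangle, rescaled to have perimeter $1$, and let $\bar c$ majorize it with error $e=C\theta^2$.

The three vertices correspond to points of $\bar c$ spanning a planar triangle $\Delta'$. A side of length $l$ corresponds to a side of $\Delta'$ of length $l'\in[l-e,l]$. As $l\le\frac12$, we have $0\le l^2-l'^2\le e$. Consider the point at fraction $t$ along the corresponding arc of $\bar c$, and the point at fraction $t$ along this side of $\Delta'$. By Stewart's formula, their squared distance is at most $t(1-t)(l^2-l'^2)\le e/4$.

The squared distance between points at given fractions along two sides of a planar triangle is linear in the squared side lengths, with coefficients in $[-1,1]$. So it changes by at most $3e$ on passing from $\Delta'$ to the comparison triangle. The total error is at most $e+\sqrt e+\sqrt{3e}\le C\theta$. ∎

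*Proof of Theorem 1.3.* Both examples are metrics on convex planar sets, within a factor $1+C\theta^2$ of the Euclidean metric. A Lipschitz loop is approximated in length by polygons, joined to it by annuli of arbitrarily small area, and polygons split into simple ones. So it suffices to bound
$$\mathcal R=4\pi\operatorname{Area}(\Omega)/\ell(\partial\Omega)^2$$
for polygonal Jordan domains $\Omega$.

Let $\Omega$ have Euclidean perimeter $2\pi r$ and Euclidean area $(1-\beta)\pi r^2$. If $\beta\ge\frac12$ then $\mathcal R\le1$, so assume $\beta<\frac12$. Let $\gamma\colon\mathbb R/2\pi\mathbb Z\to\partial\Omega$ be positively oriented with Euclidean speed $r$. As in Hurwitz's proof of the isoperimetric inequality, its Fourier coefficients satisfy $\sum(j^2-j)|\hat\gamma_j|^2=\beta r^2$. Hence there is a constant speed circle $\gamma_0$ of radius $r$ with
$$\|\gamma-\gamma_0\|_\infty+\|\gamma'-\gamma_0'\|_2\le Cr\sqrt\beta.\tag{6.1}$$

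(1) On $\mathbb R\times[-1,1]$ consider the Finsler metric
$$F_{x+iy}(e^{i\varphi})=1+\theta^2y^2(1-2\cos4\varphi).$$
It is convex for small $\theta$, and its area density is $1+2\theta^2y^2+O(\theta^4)$. Therefore
$$\mathcal R=(1-\beta)\big(1-2\theta^2Z+O(\theta^4)\big),\qquad Z=\operatorname{av}_{\partial\Omega}\,y^2(1-2\cos4\varphi)-\operatorname{av}_\Omega\,y^2.$$
For a round disc $Z=r^2/4\ge0$, because along a circle $y^2$ is a trigonometric polynomial of degree two in $\varphi$. In the strip $|\Omega|\le2\pi r$, so $r\le4$. Hence (6.1) and Green's formula give $Z\ge-C\sqrt\beta$. By Young's inequality, $\mathcal R\le1+C\theta^4$.

Let $l=2/\theta$. A path from $-l$ to $l$ within $\{|y|\le\frac14\}$ has length at least $2l(1-\theta^2/16)$. The broken line through $i$ has length $2l(1-\frac5{24}\theta^2+O(\theta^4))$, which is smaller. So a geodesic from $-l$ to $l$ leaves $\{|y|\le\frac14\}$. Together with its mirror image it forms a degenerate triangle of perimeter at most $8/\theta$ which is not ${\rm CAT}(0,\frac13)$.

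(2) Choose a smooth even function $w$, nondecreasing in $|y|$, such that
$$w(0)=1-\theta^2,\qquad w(y)=1\ \text{ for }|y|\ge1,\qquad|yw'(y)|\le\theta^4.$$
This is possible because $\int_0^1dy/y=\infty$. Equip the plane with the metric $w(y)|dz|$.

Let $y_0=\max_{\overline\Omega}|y|$ and $A=\{t:|\operatorname{Im}\gamma(t)|\le\theta^2y_0\}$. Then $w\le w(y_0)$ on $\Omega$, and $w\ge w(y_0)-\theta^3$ along $\gamma$ outside $A$. If $A$ is nonempty, then $y_0\le Cr$.

For every interval $J$ we have $|\int_{A\cap J}\operatorname{Im}\gamma'|\le2\theta^2y_0$. Apply this to the two half-periods on which $\operatorname{Im}\gamma_0'$ has constant sign. With (6.1) we get $|A|^2\le C(\theta^2+\sqrt{\beta|A|})$, and thus $|A|\le C(\theta+\beta^{1/3})$. Consequently
$$\mathcal R\le(1-\beta)\big(1+C\theta^3+C\theta^2\beta^{1/3}\big)\le1+C\theta^3.$$

The segment from $-l+2i$ to $l+2i$ is minimizing for $l\le1$. For $l\ge3/\theta$ it is not, since the broken line through $\pm l/2$ has length at most $2l+8/l-\theta^2l$. Let $l_*$ be the largest $l$ for which it is minimizing. For $l>l_*$ every minimizer meets $\{y\le1\}$. Letting $l\searrow l_*$ gives a second minimizer at $l_*$ which meets $\{y\le1\}$. The two minimizers form a degenerate triangle of perimeter at most $12/\theta$ which is not ${\rm CAT}(0,\frac13)$.

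Taking $\theta$ to be a small multiple of $\varepsilon^{1/4}$ in (1), and of $\varepsilon^{1/3}$ in (2), proves both claims.

For the last assertion, take either example and attach a copy scaled by $j$ to the point $j$ of a ray, for every $j\in\mathbb N$. This space is proper, and in case (2) it has property (ET). It satisfies the same isoperimetric inequality, since every simple loop lies in one copy. One of its asymptotic cones contains the example isometrically. ∎

## 7. Lipschitz fillings

Let $X$ be as in Theorem 1.4. In this section constants may depend on $K$, and the parameters of Sections 3–6 are no longer in use. We write $g=\|\operatorname{md}u\|$.

We first construct fillings with higher integrability. In proper spaces such fillings appear in [LWY20]. To avoid compactness we combine Ekeland's principle with Gehring's lemma, a device from [MS83].

**Lemma 7.1.** *There is $p>2$, depending only on $K$, such that every $c\colon S^1\to X$ of speed at most $1$ has a filling $u$ with $\|g\|_{L^p(D)}\le C$.*

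*Proof.* We first bound the energy. Take a filling $u_0$ of area at most $C$ and extend it by $c(z/|z|)$ outside $D$. Use the ellipse field from the proof of Proposition 3.1 in $D$, and circles outside. We get a quasiconformal homeomorphism $\phi$ of the plane, conformal outside $\overline D$, with $\phi(z)=z+O(1/z)$. The map $u_0\circ\phi^{-1}$ has energy at most $C$ on $\phi(B(0,3))$, because $\|s\|^2\le C\mathbf J(s)$ for norms with isotropic unit ball.

The area theorem gives $|\phi'-1|\le1/8$ on $|z|=3$. So $\phi$ agrees on this circle with a $2$-biLipschitz homeomorphism $\tilde\phi$ of the plane. Then $z\mapsto u_0(\phi^{-1}(\tilde\phi(3z)))$ fills $c$ with energy at most $C$.

Next, any $\gamma\in W^{1,3/2}(S^1,X)$ has a filling of energy at most $C\|\gamma'\|_{3/2}^2$. Indeed, $W^{1,3/2}(S^1)\subset H^{1/2}(S^1)$. Extending the arc length parameter to an annulus therefore joins $\gamma$ to its constant speed parametrization with this energy.

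The fillings of $c$ of energy at most $C$ are complete in the metric $|\{u\ne v\}|$. This follows from the lower semicontinuity of energy and the continuity of traces [KS93]. Ekeland's principle gives a filling $u$ whose energy exceeds that of any other filling $v$ by at most $|\{u\ne v\}|$. Extend $u$ by $c(z/|z|)$.

Replace $u$ on a disc in $D$, or on the intersection of $D$ with a small disc centred on $S^1$, by the filling just described. Choosing the radius by Fubini's theorem, we obtain
$$\operatorname{av}_{B(z,r)}g^2\le C\big(\operatorname{av}_{B(z,6r)}g^{3/2}\big)^{4/3}+C$$
for all $z$ and all $r\le1/10$. Gehring's lemma completes the proof. ∎

The next lemma is a variant of the stretching maps of Fischer and Kneuss [FK14], which rest on a covering theorem of Alberti, Csörnyei and Preiss [ACP05].

**Lemma 7.2.** *Let $E\subset\mathbb R^2$ be bounded and measurable, and let $T\ge2$. There is a $T^C$-biLipschitz homeomorphism $\phi$ of the plane with $\det D\phi\ge T$ almost everywhere on $E$ and $|\phi-\mathrm{id}|\le C\sqrt{T|E|}\log T$.*

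*Proof.* We first find a $2$-biLipschitz map with $\det D\phi\ge1+\frac14\mathbf 1_E$ and $|\phi-\mathrm{id}|\le\sqrt{|E|}$. By weak continuity of Jacobians, we may assume that $E$ consists of $n$ grid squares of side $h$.

Order the centres by the vertical cone $\{y\ge|x|\}$. Remove chains with at least $\sqrt n$ elements as long as possible. What remains splits into at most $\sqrt n$ antichains. So $E$ is covered by at most $\sqrt n$ strips $\{f_j(x)\le y\le f_j(x)+2h\}$ with $f_j$ $1$-Lipschitz, together with at most $\sqrt n$ such strips with $x$ and $y$ exchanged.

Sort the $f_j$ pointwise, and successively replace $f_j$ by $\max(f_j,f_{j-1}+2h)$. The new strips have disjoint interiors and cover the old ones. Put
$$\Theta(x,y)=\sum_j\min\big((y-f_j(x))_+,2h\big),$$
and define $\Xi$ in the same way from the second family. Then $\phi=\mathrm{id}+\frac14(\Xi,\Theta)$ has the required properties.

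Now compose $\lceil\log_{5/4}T\rceil$ such maps. At each step, stretch the image of the part of $E$ where the Jacobian is still below $T$. This image has measure at most $T|E|$. ∎

**Proposition 7.3.** *There is $M=M(K)$ with the following property. Let $B$ be a round disc and let $c\colon\partial B\to X$ have speed at most $1$. Then there are round discs $B_j$ of at most half the radius of $B$, with disjoint closures in $B$, and an $M$-Lipschitz extension of $c$ to $\overline B\setminus\bigcup B_j$ which has speed at most $1$ on each $\partial B_j$.*

*Proof.* After rescaling, $B=B(0,10)$. By Lemma 7.1 there is a continuous Sobolev map $u$ on the plane with $u(z)=c(10z/|z|)$ outside $D$ and $\|g\|_{L^p(\mathbb R^2)}\le C$.

For large $\lambda$, let $E$ be the open set where the maximal function of $g^p$ exceeds $\lambda^p$. Then $E\subset B(0,2)$ and $|E|\le C\lambda^{-p}$. By Morrey's inequality,
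$$d(u(z),u(z'))\le C\lambda|z-z'|\qquad\text{whenever }z'\notin E.\tag{7.1}$$

*Step 1: small loops.* Decompose $E$ into dyadic Whitney squares $W$, of side $s_W$. They satisfy $\operatorname{av}_Wg^p\le C\lambda^p$. Divide each $W$ into $n^2$ equal squares $Q$, where $n$ is a power of two.

Define $v$ on $\bigcup\partial Q$ as follows. It equals $u$ at all corners. Between consecutive corners it is a constant speed path of length at most twice the distance between its ends. Each $\partial Q$ contains boundedly many corners, so Morrey's inequality gives $\ell(v|_{\partial Q})\le Cs_Wn^{-1}(\operatorname{av}_Qg^p)^{1/p}$. The numbers $r_Q=s_W/n+\ell(v|_{\partial Q})$ therefore satisfy
$$\sum_{Q\subset W}r_Q^2\le C_1\lambda^2|W|,\qquad r_Q\le C\lambda n^{2/p-1}s_W,\tag{7.2}$$
with constants independent of $n$ and $\lambda$.

*Step 2: making room.* Apply Lemma 7.2 with $T=500C_1\lambda^2$. Since $p>2$, we can fix $\lambda=\lambda(K)$ so that $|\phi-\mathrm{id}|\le1$.

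Let $\frac12W$ be the square concentric with $W$ of half its side. In order of decreasing $r_Q$, choose points $y_Q\in\phi(\frac12W)$ outside the discs $\bar B(y_{Q'},6r_{Q'})$ belonging to the earlier $Q'\subset W$. This is possible because $36\pi\sum r_Q^2<T|W|/4$. The discs $B(y_Q,3r_Q)$ are disjoint. By (7.2), we can fix $n=n(K)$ so large that they lie in $\phi(W)$. From now on $M$ denotes constants depending only on $K$.

The $n^2$ points $\phi^{-1}(y_Q)$ lie in $\frac12W$ and are $s_W/M$-separated. Up to scaling, such labelled configurations form a compact subset of the configuration space of the open square, which is connected. So an $M$-biLipschitz homeomorphism of $W$, fixing $\partial W$, takes the centre of each $Q$ to $\phi^{-1}(y_Q)$. Precomposing with these homeomorphisms, we may assume that $\phi$ maps the centre of $Q$ to $y_Q$.

*Step 3: the extension.* Let $\Pi$ retract each $Q$, minus its centre, radially onto $\partial Q$. On $\bar B(0,5)$ define
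$$V=u\circ\phi^{-1}\ \text{ outside }\phi(E),\qquad V=v\circ\Pi\circ\phi^{-1}\ \text{ on }\phi(E)\setminus\bigcup B(y_Q,2r_Q).$$
On $5\le|y|\le10$ use the first formula, with $\phi^{-1}$ interpolated linearly to the identity. Then $V=c$ on $\partial B$.

Each annulus $r_Q\le|y-y_Q|\le2r_Q$ is filled by two homotopies. In the first we evaluate $v\circ\Pi\circ\phi^{-1}$ on circles around $y_Q$ whose radii shrink from $2r_Q$ to $s_W/M$. The last circle lies in $\phi(Q)$, so its image is a degree one reparametrization of $v|_{\partial Q}$. In the second we interpolate linearly between the lifted arc length parameter of this loop and that of the constant speed parametrization. Both homotopies are $M$-Lipschitz. The speed on $\partial B(y_Q,r_Q)$ is at most $1$. We take the discs $B(y_Q,r_Q)\subset B(0,3)$ as the $B_j$.

The map $V$ is $M$-Lipschitz on each set $\phi(W)\setminus\bigcup B_j$, since these sets are uniformly quasiconvex. For $z\in W$ with $\phi(z)$ in this set, we also have
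$$d(V(\phi(z)),u(z))\le C\lambda\operatorname{dist}(z,\mathbb R^2\setminus E).\tag{7.3}$$
Consider a segment joining two points in the domain of $V\circ\phi$. If it lies in $E$, it meets finitely many $W$, and we add the Lipschitz estimates on them. Otherwise we use (7.1) and (7.3) with a point of the segment outside $E$. So $V$ is $M$-Lipschitz. ∎

*Proof of Theorem 1.4.* By scaling, assume that $c$ has speed at most $1$. Apply Proposition 7.3 to $D$, then to each of the discs it produces, and so on. The map obtained at each stage is $M$-Lipschitz with the same $M$, as one sees by splitting segments where they cross the boundary circles. The radii of the remaining discs tend to zero, so the union of the domains is dense in $\overline D$. Since $X$ is complete, the map extends to an $M$-Lipschitz map on $\overline D$. ∎
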